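\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\VV{\mathbb{V}}
\def\E{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\Gc{\mathcal{G}}
\def\Hc{\mathcal{H}}
\def\M{\mathcal{M}}
\def\Ol{\mathcal{O}}
\def\Ac{\mathcal{A}}
\def\Lc{\mathcal{L}}
\def\Nc{\mathcal{N}}
\def\Df{\mathfrak{D}}
\def\g{\mathfrak{g}}
\def\an{\mathrm{an}}
\def\ad{\mathrm{ad}}
\def\cl{\mathrm{cl}}
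\def\spe{\mathrm{sp}}
\def\Spa{\mathrm{Spa}}
\def\GL{\mathrm{GL}}
\def\Gr{\mathrm{Gr}}
\def\Ext{\mathrm{Ext}}
\def\BC{\mathcal{BC}}
\def\et{\text{\'et}}
\def\ov{\overline}
\def\wt{\widetilde}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}

\begin{document}

\title{On algebraic subvarieties of $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which algebraic subvarieties of a flag variety can be moved into the admissible locus of a basic $p$-adic period domain: for a simple group $G$, they are those whose dimension is at most the rank of $G$ over the $p$-adic field. We also prove B\'ezout's theorem for all closed Newton strata, although these are in general neither algebraic nor analytic subvarieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $G$ be a connected reductive group over a $p$-adic field $F$, let $\mu$ be a minuscule cocharacter, and let $[b]\in B(G,\mu)$ be the basic class. We write $\Fc$ for the flag variety of $(G,\mu)$ over a complete algebraically closed field $C$. A point $x$ of $\Fc$ defines a modification $\E_{b,x}$ of the $G$-bundle $\E_b$ on the Fargues-Fontaine curve. Sorting points by the isomorphism class of $\E_{b,x}$ gives the Newton stratification
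\[ \Fc^{\an}=\coprod_{[b']}\Fc^{[b']}. \]
The stratum $\Fc^{[b']}$ has codimension $\langle \nu_{b'},2\rho\rangle$. The open stratum is the admissible locus $\Fc^a$. It is the image of the period map of the local Shimura variety, and it carries the local system predicted by Rapoport and Zink \cite{RZ}.

The admissible locus lies in the weakly admissible locus $\Fc^{wa}$, whose complement is a union of Schubert varieties. The two have the same points over discretely valued fields \cite{CoFo}, but Hartl found that they may differ \cite{Har}. Chen, Fargues and Shen proved that they are equal exactly when $B(G,\mu)$ is fully Hodge-Newton decomposable (\cite{CFS} theo.~6.1); see \cite{Ch, Sh, Vi} for extensions. This happens only for a short list of pairs $(G,\mu)$. Outside this list, $\Fc^a$ is still connected \cite{GL}, but it has no quasi-compact fundamental domain \cite{Mi, Shr}, and its complement is a transcendental object. Indeed, a stratum contained in $\Fc^{wa}\setminus \Fc^a$ has no classical point at all.

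The theorem of Colmez and Fontaine concerns a single filtration, and that of Chen, Fargues and Shen concerns the universal family of filtrations. In this article we consider the algebraic families between these two extremes. Given a closed subvariety $Y\subset \Fc$, must $Y$ contain a non-admissible point? Which Newton strata must it meet? For $Y=\Fc$ the first question was settled by Rapoport \cite{Ra}: the equality $\Fc^a=\Fc$ holds essentially only in the Lubin-Tate case. In general the answer is the following.

\begin{theorem}[theo.~\ref{theo:main}]\label{theo:intro 1}
Suppose that $G_{ad}$ is $F$-simple, of $F$-rank $r$. A closed subvariety $Y\subset \Fc$ has a translate $gY$, $g\in G(C)$, contained in $\Fc^a$ if and only if $\dim Y\leq r$.
\end{theorem}

Thus, for any non-central $\mu$, the largest dimension of a projective variety inside $\Fc^a$ is $r$. The two classical examples are Drinfeld's space, where $r=0$, and the Gross-Hopkins period space $\PP^{n-1}$ for $\GL_n$, where $r=n-1$. The rank plays here the role that the dimension of the compact cycles plays for the period domains of Griffiths \cite{GS}.

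For the second question, we show that Newton strata intersect algebraic varieties as if they were algebraic cycles. Let $\Fc^{\geq [b']}$ be the union of the strata indexed by the classes $\geq [b']$.

\begin{theorem}[theo.~\ref{theo:bezout}, coro.~\ref{coro:bezout Newton}]\label{theo:intro 2}
Each $\Fc^{\geq [b']}$ has an effective class $\cl(\Fc^{\geq [b']})$ in the Chow ring of $\Fc$, whose part of largest dimension has codimension $\langle\nu_{b'},2\rho\rangle$, with the following property. For a closed subvariety $Y\subset \Fc$,
\begin{enumerate}
\item if $[Y]\cdot \cl(\Fc^{\geq [b']})\neq 0$, then every translate of $Y$ meets $\Fc^{\geq [b']}$;
\item if $[Y]\cdot \cl(\Fc^{\geq [b']})=0$, then a general translate of $Y$ does not meet $\Fc^{\geq [b']}$.
\end{enumerate}
In particular, a general linear section of $\Fc$ of dimension $m$ meets exactly the Newton strata of codimension at most $m$.
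\end{theorem}

The class is that of the reduction of the stratum modulo the maximal ideal of $\Ol_C$. For an algebraic subvariety in place of $\Fc^{\geq [b']}$, assertion (1) holds because the set of $g$ such that $gY$ meets it is Zariski closed. We need a replacement for this fact. The Hodge-Tate period map parametrizes each stratum by a pro-\'etale cover of a rigid space without boundary. We prove that a closed set with such parametrizations fills an affine space as soon as it contains the Gauss point of one polydisc (theo.~\ref{theo:remmert}). The reason is that a Gauss point does not move when the coordinates are perturbed slightly, so that a map defined at infinite level can be replaced by a map defined at finite level.

Theorem \ref{theo:intro 1} requires two more ingredients. The first is that the non-admissible locus has codimension at least $r+1$. We deduce this from He's description of $B(G)$ \cite{He1, He2}. The same number occurs for unstable bundles on elliptic curves, in the work of Helmke-Slodowy \cite{HS} and Friedman-Morgan \cite{FM}. The second is a vanishing theorem for coherent cohomology on the coverings of a projective variety $Y\subset \Fc^a$ defined by the local system. It is in the spirit of the conjecture of Hansen and Scholze that local Shimura varieties are Stein (\cite{Han} conj.~1.10; see \cite{Ya} for a special case). We do not assume this conjecture, and we prove what we need starting from an embedding into a perfectoid ball modelled on \cite{SW1}. Since the Bruhat-Tits building has dimension $r$, it then follows that $\dim Y\leq r$.

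The text is organized as follows. Section \ref{sec:Newton} recalls the Newton stratification. Section \ref{sec:proanalytic} introduces pro-analytic subsets, and section \ref{sec:bezout} proves B\'ezout's theorem for them. Sections \ref{sec:codim} and \ref{sec:vanishing} contain the codimension estimate and the vanishing theorem, which are combined in section \ref{sec:main}. Section \ref{sec:examples} gives examples and lists what we leave open. In particular, we do not compute the classes of the individual strata, and we treat only basic $b$ and minuscule $\mu$.

\section*{Notations}

\begin{itemize}
\item $F$ is a finite extension of $\Q_p$, $\breve F$ is the completion of its maximal unramified extension, and $\sigma$ is the Frobenius.
\item $C$ is a complete algebraically closed extension of $\breve F$, with ring of integers $\Ol_C$ and residue field $k$.
\item A variety is an integral separated scheme of finite type over a field. If $X$ is a variety over $C$, then $X^{\an}$ is its Berkovich space \cite{Be}. We often write $Y$ for $Y^{\an}$. To say that two subsets meet means that they have a common Berkovich point.
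\item For a point $x$ of an analytic space over $C$, $\Hc(x)$ is its completed residue field, and $t(x)$ is the transcendence degree over $k$ of the residue field of $\Hc(x)$.
\item Affinoid spaces are strictly affinoid. We view rigid spaces as adic spaces or as diamonds when convenient.
\item $G$ is a connected reductive group over $F$ with Lie algebra $\g$, $\mu$ is a minuscule cocharacter, $[b]\in B(G,\mu)$ is basic, and $J_b$ is the $\sigma$-centralizer of $b$.
\item $\Fc$ is the flag variety of $(G,\mu)$ over $C$, and $d=\dim \Fc$.
\item For $[b']\in B(G)$, $\nu_{b'}$ is its dominant Newton point, $\kappa(b')$ is its Kottwitz invariant, and $d(b')=\langle \nu_{b'},2\rho\rangle$, where $2\rho$ is the sum of the positive roots.
\item $\BC(\E)$ is the Banach-Colmez space of sections of a sheaf $\E$ on the Fargues-Fontaine curve, and $\infty$ is the point of the curve given by $C$.
\end{itemize}

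\section{The Newton stratification}\label{sec:Newton}

We recall some results from \cite{CFS} sec.~5 and \cite{CS}. The flag variety and its stratification do not change when $G$ is replaced by $G_{ad}$. \emph{In all proofs we therefore assume that $G$ is adjoint.}

The stratum $\Fc^{[b']}\subset \Fc^{\an}$ is the set of points $x$ such that $\E_{b,x}\simeq \E_{b'}$ over an algebraically closed field. There are finitely many non-empty strata, and their indices satisfy $\kappa(b')=0$. We consider only those. The subset $\Fc^{\geq [b']}$ is closed, hence compact, and $\Fc^a=\Fc^{[1]}$ is the only basic stratum. If $[b_1]<[b_2]$, then $d(b_1)<d(b_2)$.

Let $\M_{b'}$ be the diamond over $C$ which classifies a point $x$ of $\Fc$ together with an isomorphism $\E_{b'}\simeq \E_{b,x}$. By the twin towers principle (\cite{CFS} sec.~5.1 and prop.~5.3), it is a local Shimura variety at infinite level for the group $J_b$, and it has the following two properties.
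\begin{enumerate}
\item[(M1)] For a compact open subgroup $K\subset J_b(F)$, the map $\M_{b'}\ra \M_{b'}/K$ is a pro-\'etale $K$-torsor. The quotient is a smooth rigid space of dimension $d$ which is partially proper, that is, without boundary (see also \cite{SW2} lectures 23 and 24).
\item[(M2)] The projection $\pi:\M_{b'}\ra \Fc$, which is the Hodge-Tate period map, is a torsor over $\Fc^{[b']}$ under $\wt J_{b'}=\underline{\mathrm{Aut}}(\E_{b'})$.
\end{enumerate}
For $[b']=[1]$, the torsor in (M2) is the $G(F)$-local system on $\Fc^a$.

The next lemma is the dimension formula of \cite{CS} prop.~4.2.23 and \cite{CFS} prop.~5.3. We recall the argument, since we need this precise form.

\begin{lemma}\label{lemma:trdeg}
The maximum of $t(x)$ for $x\in \Fc^{[b']}$ is $d-d(b')$.
\end{lemma}

\begin{proof}
As a diamond, $\wt J_{b'}$ is the product of $\underline{J_{b'}(F)}$ and of the Banach-Colmez space of the part of $\ad\,\E_{b'}$ of positive slopes (\cite{FS} prop.~III.5.1). This part has degree $d(b')$, and its slopes are at most $1$ because $\mu$ is minuscule. Its Banach-Colmez space is thus a perfectoid open polydisc of dimension $d(b')$ (\cite{FS} prop.~II.2.5).

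Let $C_x$ be a completed algebraic closure of $\Hc(x)$. A point of the fibre of $\pi$ over $C_x$ and its image $z\in\M_{b'}/K$ have completed residue fields with the same completed algebraic closure. Hence, as we run through this fibre, the maximum of $t(z)$ is $t(x)+d(b')$. On the other hand, the maximum of $t(z)$ on $\M_{b'}/K$ is $d$.
\end{proof}

\section{Pro-analytic subsets}\label{sec:proanalytic}

\subsection{Definition and first properties}

A \emph{tower} is a cofiltered system $(W_i)$ of affinoid spaces over $C$ whose transition maps are finite, \'etale and surjective. We write $W=\varprojlim W_i$ for the limit of the Berkovich spaces, and $\Ol(W)$ for the completion of $\varinjlim \Ol(W_i)$ for the supremum seminorm. Then $W$ is the Berkovich spectrum of $\Ol(W)$, and it maps onto each $W_i$. A point of $W$ is \emph{interior} if its image in $W_i$ lies outside the boundary of $W_i$. This condition does not depend on $i$.

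\begin{definition}
Let $X$ be a variety over $C$ and let $S\subset X^{\an}$. A \emph{chart} for $S$ at $x\in S$ consists of a tower $W$, an interior point $z\in W$, an affine open subset $X_0\subset X$ and a homomorphism of $C$-algebras $\Ol(X_0)\ra \Ol(W)$, such that the induced map $W\ra X^{\an}$ has image in $S$ and sends $z$ to $x$. We call $S$ \emph{pro-analytic} if it has a chart at each of its points.
\end{definition}

A chart can be shrunk. Indeed, the preimages of the affinoid neighbourhoods of the images of $z$ in the $W_i$ form a basis of neighbourhoods of $z$, and each of them is a tower in which $z$ is interior. A function which vanishes nowhere on a tower is invertible. Being pro-analytic is therefore a local property for the Zariski topology of $X$.

\begin{lemma}\label{lemma:permanence}
Pro-analytic subsets are stable under unions, under images by morphisms of varieties, and under preimages by Zariski locally trivial fibrations.
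\end{lemma}

\begin{proof}
The first assertion is clear, and the second follows by shrinking charts. For the third, we may assume that the fibration is a projection $X\times Q\ra X$. Let $x'$ be a point above $x\in S$, and let $(W,z)$ be a chart at $x$. Choose an affinoid neighbourhood $W'$ of the image of $x'$ in $Q^{\an}$. Embedding $\Hc(z)$ and $\Hc(x')$ in a common complete extension of $\Hc(x)$, we obtain a point of the tower $(W_i\times W')$ which lies above $z$ and maps to $x'$. It is interior, because both of its projections are.
\end{proof}

\begin{proposition}\label{prop:strata proanalytic}
Every Newton stratum is pro-analytic.
\end{proposition}

\begin{proof}
Let $x\in \Fc^{[b']}$, and choose a point of $\M_{b'}$ above it. By (M1), the image of this point in $\M_{b'}/K$ is an interior point of a connected affinoid neighbourhood $W_0$. The limit of all pointed connected finite \'etale covers of $W_0$ is affinoid perfectoid (\cite{Sc}, proof of prop.~4.8). So is its fibre product $W$ with $\M_{b'}$ over $\M_{b'}/K$. This is a tower, and $\pi$ induces a morphism of adic spaces $W\ra \Fc$ with image in $\Fc^{[b']}$, which sends an interior point to $x$. Rational subsets of $W$ are again perfectoid towers (\cite{Sc} lemma 4.5). We obtain a chart by shrinking $W$ until it maps to an affine open subset of $\Fc$.
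\end{proof}

\subsection{A substitute for Remmert's theorem}

For $a\in C^n$ and $s\in \R_{>0}^n$, let $\eta_{a,s}\in (\A^n)^{\an}$ be the Gauss point of the closed polydisc with centre $a$ and polyradius $s$. It is the norm
\[ \Big|\sum_\nu c_\nu (T-a)^\nu\Big|_{a,s}=\max_\nu |c_\nu|s^\nu . \]
These points lie in every non-empty Zariski open subset. They are dense, because $\eta_{a,s}$ tends to $a$ as $s$ tends to $0$. We use two facts about them.
\begin{enumerate}
\item[(G1)] Let $u,u'$ be two $n$-tuples in a complete extension of $C$, with $|u_j-u_j'|<s_j$ for all $j$. If $u$ defines the point $\eta_{a,s}$, then so does $u'$. Indeed, Taylor's formula gives $|P(u')-P(u)|<|P|_{a,s}$ for every polynomial $P\neq 0$.
\item[(G2)] If a morphism from an affinoid space to $(\A^n)^{\an}$ sends an interior point to $\eta_{a,s}$, then its image is a neighbourhood of $\eta_{a,s}$. Indeed, $\eta_{a,s}$ is an Abhyankar point, whose local ring is a field, so the morphism is flat near the given point (\cite{Du} sec.~10.3). Flat morphisms without boundary are open (\cite{Du} sec.~9.2).
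\end{enumerate}

\begin{theorem}\label{theo:remmert}
Let $H\subset \A^n$ be a non-empty Zariski open subset, and let $S\subset H^{\an}$ be closed and pro-analytic. If $S$ contains one point $\eta_{a,s}$, then $S=H^{\an}$.
\end{theorem}

\begin{proof}
Put $\Sigma_a=\{s\in \R_{>0}^n\mid \eta_{a,s}\in S\}$. This set is closed. We show that it is open.

Let $s\in \Sigma_a$, and let $(W,z)$ be a chart at $\eta_{a,s}$. Let $u=(u_1,\dots,u_n)\in \Ol(W)^n$ be the pullback of the coordinates. Fix $0<\varepsilon<\min_j s_j$. There are an index $i$ and a tuple $u'\in \Ol(W_i)^n$ such that $|u_j-u'_j|\leq \varepsilon$ on $W$ for all $j$. By (G1), the morphism $u':W_i\ra (\A^n)^{\an}$ sends the image of $z$ to $\eta_{a,s}$. By (G2), for all $s'$ close to $s$ there is a point $y\in W$ with $u'(y)=\eta_{a,s'}$. We may assume that $\min_j s'_j>\varepsilon$. Then (G1) gives $u(y)=\eta_{a,s'}$, and so $s'\in \Sigma_a$.

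Since $\R_{>0}^n$ is connected, $\Sigma_a$ is either empty or everything. For two centres $a,a'$ we have $\eta_{a,s}=\eta_{a',s}$ when all the $s_j$ are large. Thus $S$ contains all the points $\eta_{a,s}$. As it is closed, it equals $H^{\an}$.
\end{proof}

\section{B\'ezout's theorem for Newton strata}\label{sec:bezout}

\subsection{The class of a compact subset}

Fix a split reductive model $\Gc$ of $G_C$ over $\Ol_C$. It determines a smooth projective homogeneous model of $\Fc$. We denote the special fibres by $\ov G$ and $\ov \Fc$, and the reduction map by
\[ \spe:\Fc^{\an}\lra \ov\Fc . \]
The preimage of a Zariski open subset under $\spe$ is compact. Specialization identifies the Chow rings of $\Fc$ and $\ov\Fc$, both of which have the Schubert classes as a basis. We say that a property holds for a \emph{general} translate $gY$ if it holds for all $g\in \Gc(\Ol_C)$ whose reduction lies in some dense open subset of $\ov G$.

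\begin{definition}
For a compact subset $S\subset \Fc^{\an}$, let $\ov S$ be the Zariski closure of $\spe(S)$. We define $\cl(S)$ as the sum of the classes of the irreducible components of $\ov S$.
\end{definition}

\begin{lemma}\label{lemma:generic lifts}
Every generic point $\xi$ of $\ov S$ lies in $\spe(S)$.
\end{lemma}

\begin{proof}
As $U$ runs through the open neighbourhoods of $\xi$, the sets $S\cap \spe^{-1}(U)$ form a filtered family of non-empty compact sets. The reduction of a point of their intersection is a generalization of $\xi$ in $\ov S$, hence is $\xi$.
\end{proof}

\begin{theorem}\label{theo:bezout}
Let $S\subset \Fc^{\an}$ be compact and pro-analytic, and let $Y\subset \Fc$ be a closed subvariety.
\begin{enumerate}
\item If $[Y]\cdot \cl(S)\neq 0$, then $gY\cap S\neq\emptyset$ for all $g\in G(C)$.
\item If $[Y]\cdot \cl(S)=0$, then $gY\cap S=\emptyset$ for a general translate $gY$.
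\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ov Y$ be the special fibre of the flat closure of $Y$. Its cycle is effective, of class $[Y]$. Let $Y'$ and $Z$ be irreducible components of $\ov Y$ and $\ov S$. By Kleiman's theorem \cite{Kl}, a general translate of $Y'$ meets $Z$ properly. Hence $[Y']\cdot[Z]$ is effective, and it is zero if and only if a general translate of $Y'$ is disjoint from $Z$. Consequently $[Y]\cdot\cl(S)$ vanishes if and only if all the products $[Y']\cdot [Z]$ do. In that case the reductions of a general $gY$ and of $S$ are disjoint, which proves (2).

For (1), consider the set
\[ \wt I=\{(g,y)\in (G_C\times Y)^{\an}\mid gy\in S\}, \]
and its image $I$ in $G_C^{\an}$. Since $Y$ is proper, $I$ is closed. The action map $G_C\times Y\ra \Fc$ is $G_C$-equivariant, and an orbit map $G_C\ra \Fc$ has Zariski local sections. So the action map is a Zariski locally trivial fibration. By lemma \ref{lemma:permanence}, the sets $\wt I$ and $I$ are pro-analytic.

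Choose $Y'$ and $Z$ with $[Y']\cdot[Z]\neq 0$. Then every translate of $Y'$ meets $Z$, so that
\[ T=\{(\bar g,\bar y)\in \ov G\times Y'\mid \bar g\bar y\in Z\} \]
maps onto $\ov G$. The scheme $T$ is irreducible, since it is a locally trivial fibration over $Z\times Y'$ whose fibre is a parabolic subgroup. We lift its generic point to $\wt I$ in three steps, through complete algebraically closed fields $C\subset C_1\subset C_2\subset C_3$.

By lemma \ref{lemma:generic lifts}, there is a $C_1$-point $x$ of $S$ whose reduction is generic in $Z$. Every generic point of the special fibre of a flat model lifts to the analytic generic fibre (\cite{Be} prop.~2.4.4). So there is $y\in Y(C_2)$ whose reduction is generic in $Y'$ over the residue field of $C_1$. Applying the same fact to the smooth $\Ol_{C_2}$-scheme $\{g\in \Gc\mid gy=x\}$, we get $g\in \Gc(\Ol_{C_3})$ with $gy=x$ whose reduction is generic in the special fibre of this scheme.

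The pair $(g,y)$ defines a point of $\wt I$, and reduces to the generic point of $T$. Hence $g$ reduces to the generic point of $\ov G$. Identify the big cell of $\Gc$ with an open subscheme of an affine space over $\Ol_C$. The coordinates of $g$ have algebraically independent residues over $k$, which means that $g$ defines the Gauss point of the unit polydisc. By theorem \ref{theo:remmert}, $I$ contains the analytic big cell. Being closed, it is all of $G_C^{\an}$.
\end{proof}

The class $\cl(S)$ depends on the model $\Gc$. The theorem shows that the vanishing of $[Y]\cdot \cl(S)$ does not.

\subsection{The dimension of the reduction}

\begin{proposition}\label{prop:dimension}
If $S\subset \Fc^{\an}$ is non-empty, compact and pro-analytic, then
\[ \dim \ov S=\max_{x\in S}t(x). \]
\end{proposition}

\begin{proof}
Lemma \ref{lemma:generic lifts} gives the inequality $\leq$. Conversely, let $x\in S$ with $\delta=t(x)>0$. Embed the model of $\Fc$ in a projective space over $\Ol_C$. There are homogeneous polynomials $P_0,\dots,P_\delta$ of the same degree, with $P_0(x)\neq0$, such that the elements $f_i=(P_i/P_0)(x)$, $1\leq i\leq \delta$, have absolute value $1$ and algebraically independent residues. Extend them to a basis $P_0,\dots,P_N$ of the space $V$ of polynomials of that degree, and define $f_j$ in the same way for all $j\geq 1$.

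Let $I\subset (V^\delta)^{\an}$ be the set of $\delta$-tuples of polynomials having a common zero on $S$. The incidence variety in $\Fc\times V^\delta$ is a vector bundle over $\Fc$ and is proper over $V^\delta$. Hence $I$ is pro-analytic and closed.

Choose $c\in C^\times$ with $|cf_j|<1$ for all $j$. Adjoin to $\Hc(x)$ indeterminates $u_{ij}$, for $1\leq i\leq \delta$ and $1\leq j\leq N$, with the Gauss norm of radius $1$. Put
\[ v_i=f_i+c\sum_j u_{ij}f_j,\qquad Q_i=P_i+c\sum_j u_{ij}P_j-v_iP_0 . \]
The $Q_i$ vanish at $x$, so they define a point of $I$. The residues of the $u_{ij}$ and the $v_i$ are algebraically independent over $k$, so this point is the Gauss point of a polydisc. By theorem \ref{theo:remmert}, any $\delta$ elements of $V$ have a common zero on $S$. If $\dim \ov S<\delta$, we could find $\delta$ elements of $V$ with coefficients in $\Ol_C$ whose reductions have no common zero on $\ov S$. This is a contradiction.
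\end{proof}

\begin{corollary}\label{coro:bezout Newton}
Theorem \ref{theo:bezout} applies to every closed union of Newton strata. The reduction of $\Fc^{\geq [b']}$ has dimension $d-d(b')$. If $Y\subset \Fc$ is a complete intersection of ample divisors, of dimension $m$, then a general translate of $Y$ meets $\Fc^{[b']}$ if and only if $d(b')\leq m$.
\end{corollary}

\begin{proof}
The first assertion follows from proposition \ref{prop:strata proanalytic}, and the second from proposition \ref{prop:dimension} and lemma \ref{lemma:trdeg}. If $d(b')>m$, then $[Y]\cdot \cl(\Fc^{\geq [b']})=0$ for dimension reasons. If $d(b')\leq m$, cut $Y$ by further ample divisors to get a complete intersection $Y_1$ of dimension $d(b')$. By ampleness $[Y_1]\cdot \cl(\Fc^{\geq[b']})\neq 0$, so every translate of $Y_1$ meets $\Fc^{\geq [b']}$. A general translate of $Y_1$ avoids the strata of larger codimension, and hence meets $\Fc^{[b']}$.
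\end{proof}

\section{The codimension of the non-admissible locus}\label{sec:codim}

\begin{proposition}\label{prop:codim}
Suppose that $G$ is adjoint and $F$-simple, of $F$-rank $r$. If $[b']\in B(G)$ is not basic and $\kappa(b')=0$, then $d(b')\geq r+1$.
\end{proposition}

\begin{proof}
Fix a $\sigma$-stable alcove in a $\sigma$-stable apartment of the building of $G(\breve F)$. Let $\wt W=W_a\rtimes \Omega$ be the Iwahori-Weyl group, $\wt{\mathbb S}$ its set of simple reflections and $\ell$ the length function. The $\sigma$-fixed part of the alcove is an alcove of the building of $G(F)$. It is a simplex of dimension $r$, and its vertices correspond to the $\sigma$-orbits in $\wt{\mathbb S}$ (\cite{Ti} 1.10, 1.11). There are thus $r+1$ orbits.

By a theorem of He (\cite{He1} theo.~3.7, \cite{He2} sec.~1), the class $[b']$ is represented by a $\sigma$-straight element $w\in \wt W$, that is, an element with $\ell(w)=d(b')$. The invariant $\kappa(b')$ is the image of $w$ in the coinvariants $\Omega_\sigma$. It is zero, so after replacing $w$ by $\tau^{-1}w\sigma(\tau)$ for some $\tau\in\Omega$ we may assume that $w\in W_a$. This does not change the length.

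Let $\mathbb I\subset \wt{\mathbb S}$ be the union of the $\sigma$-orbits of the reflections occurring in a reduced word for $w$. Since $G$ is $F$-simple, $\sigma$ permutes the components of the affine Dynkin diagram transitively. If $\mathbb I\neq \wt{\mathbb S}$, then $\mathbb I$ misses a vertex in each component, and so generates a finite $\sigma$-stable group. The Newton point of $w$ is then zero, contrary to our assumption. Hence each of the $r+1$ orbits occurs in $w$, and $\ell(w)\geq r+1$.
\end{proof}

\section{A vanishing theorem}\label{sec:vanishing}

In this section $G$ is adjoint, and $Y\subset \Fc$ is a closed subvariety contained in $\Fc^a$, which we view as an adic space. Let $L$ be the restriction to $Y$ of the anticanonical bundle of $\Fc$. It is very ample. Let
\[ \wt Y\lra Y \]
be the $G(F)$-torsor of isomorphisms $\E_1\simeq \E_{b,x}$. For a compact open subgroup $K\subset G(F)$, the quotient $Y_K=\wt Y/K$ is a rigid space, separated and \'etale over $Y$ (\cite{CFS} theo.~3.3). Pullbacks of $L$ are again denoted by $L$.

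\subsection{Functions and sections at infinite level}

\begin{lemma}\label{lemma:functions}
\begin{enumerate}
\item There are topologically nilpotent functions $x_1,\dots,x_N$ on $\wt Y$ such that, for each $\varpi\in C$ with $0<|\varpi|<1$, the open subset $\{|x_j|\leq |\varpi|\text{ for all }j\}$ is quasi-compact.
\item There is a $G(F)$-equivariant surjection $(\bigwedge^d\g)\otimes_F \Ol_{\wt Y}\ra L^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a generator of the maximal ideal of $B_{dR}^+(C)$. Let $\Xi$ and $\Xi_x$ be the completions at $\infty$ of $\ad\,\E_b$ and $\ad\,\E_{b,x}$. The weights of $\mu$ on $\g$ lie in $\{-1,0,1\}$. So there is locally a grading $\Xi=\Xi_{-1}\oplus \Xi_0\oplus \Xi_1$ with
\[ \Xi_x=\xi\,\Xi_{-1}\oplus \Xi_0\oplus \xi^{-1}\Xi_1 . \]

(1) We obtain an inclusion $\ad\,\E_{b,x}\subset (\ad\,\E_b)(\infty)$. The Banach-Colmez space of its cokernel is an extension of vector bundles on $Y$, hence is separated over $Y$. Therefore the $F$-local system
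\[ \VV=\BC(\ad\,\E_{b,x})=\wt Y\times^{G(F)}\g \]
is a closed subsheaf of $Y\times \BC((\ad\,\E_b)(\infty))$. The group $G$ is a closed subgroup of $\mathrm{SL}(\g)$, so $G(F)$ is closed in $\mathrm{End}_F(\g)$. Hence the natural map $\wt Y\ra \underline{\mathrm{Hom}}(\g,\VV)$ is a closed immersion.

Since $b$ is basic, $\ad\,\E_b$ is semi-stable of slope $0$, and so $(\ad\,\E_b)(\infty)\simeq \Ol(1)^{\dim G}$ on the curve attached to $C^\flat$. Altogether $\wt Y$ is closed in $Y\times \BC(\Ol(1))^N$, with $N=(\dim G)^2$. Now $\BC(\Ol(1))$ is a perfectoid open unit disc and $Y$ is quasi-compact. We take for $x_j$ the coordinates on the $N$ discs.

(2) The Lie algebra of the stabilizer of $x$ is the image of $\Xi\cap \Xi_x$ in $\Xi/\xi\Xi$, that is, the image of $\Xi_0\oplus \Xi_1$. Its nilradical is the image of $\Xi_1$, and the Killing form identifies it with $\Omega^1_\Fc$. This nilradical is also the image of the map
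\[ \xi:\Xi_x/\xi\Xi_x\lra \Xi/\xi\Xi . \]
On $\wt Y$ the source is $\g\otimes_F\Ol_{\wt Y}$. We get an equivariant surjection $\g\otimes_F\Ol_{\wt Y}\ra \Omega^1_\Fc$, and we take its $d$-th exterior power.
\end{proof}

Fix a compact open subgroup $K\subset G(F)$ and $\varpi$ as above. The stabilizer of a quasi-compact open subset of $\wt Y$ is open. Hence
\[ \wt D=\{y\in \wt Y\mid |x_j(\gamma y)|\leq |\varpi|\text{ for all }j\text{ and all }\gamma\in K\} \]
is a finite intersection of quasi-compact open subsets. We put $D=D_{K,\varpi}=\wt D/K$. These are quasi-compact open subsets of $Y_K$, and they exhaust $Y_K$ as $|\varpi|$ tends to $1$.

\subsection{A formal model}

The bundle $L$ is ample, while its inverse is generated by sections at infinite level. We transfer both facts to the special fibre of a model of $D$.

\begin{lemma}\label{lemma:model}
There is an admissible formal model $\Df$ of $D$ over $\Ol_C$ with the following properties.
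\begin{enumerate}
\item $L$ extends to a line bundle $\Lc$ on $\Df$.
\item A positive power of $L$ extends to a line bundle $\Ac$ which is ample on $\Df_k$.
\item A negative power of $L$ extends to a line bundle $\Nc$ which is generated by its global sections on $\Df_k$.
\item There is a proper morphism from $\Df_k$ to an affine space over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: descent to finite level.} Put $f_j=x_j/\varpi\in \Ol^+(\wt D)$. Let $s_1,\dots,s_M$ be the sections of $L^{-1}$ given by a basis of a $K$-stable lattice in $\bigwedge^d\g$. They generate a $K$-stable invertible $\Ol^+$-submodule of $L^{-1}$ on $\wt D$. Integrality and congruences for sections of powers of $L^{-1}$ refer to this submodule. As $\wt D$ is quasi-compact, an open normal subgroup $K'\subset K$ fixes all the $f_j$ and $s_l$ modulo $p$.

Cover $D$ by finitely many connected affinoids $U$ on which $L$ is trivial. The universal pro-finite-\'etale cover of $U$ is affinoid perfectoid, the functions from finite level are dense on it, and it admits a map to $\wt D$ over $D$. Let $s$ be one of the $f_j$ or $s_l$. For $\gamma$ in a set of representatives of $K/K'$, choose a section $s_\gamma\equiv\gamma^*s \bmod p$ defined on a finite \'etale cover $U'\ra U$. Consider the monic polynomial
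\[ \mathrm{N}_{U'/U}\prod_{\gamma}(T-s_\gamma). \]
After replacing these polynomials by suitable powers, we may assume that they have the same degree $n$ for all $s$ and all $U$. We call them $Q_{s,U}$. Let $y$ be a point of $\wt D$ above $U$, with values in an algebraically closed affinoid field $(C',C'^+)$. The product $\prod_\gamma(T-s(\gamma y))$ depends, modulo $p$, only on the $K$-orbit of $y$. Therefore
\begin{equation}\label{eq:charpoly}
Q_{s,U}(T)(y)\equiv \prod_{\gamma\in K/K'}\big(T-s(\gamma y)\big)^{n/[K:K']} \bmod p .
\end{equation}
Write $Q_{s,U}=T^n+\sum_{i=1}^n a_{s,U,i}T^{n-i}$. For $s=f_j$ the coefficient $a_{s,U,i}$ is a function on $U$, and for $s=s_l$ it is a section of $L^{-i}$. By (\ref{eq:charpoly}), these coefficients are integral and agree modulo $p$ on the overlaps.

At each point, some $s_l(y)$ generates the integral structure. The reduction of $Q_{s_l,U}$ modulo the maximal ideal of $C'^+$ then has a non-zero root, so one of the $a_{s_l,U,i}$ is a generator. Thus the sections
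\[ e_{l,U,i}=(a_{s_l,U,i})^{n!/i}\in \Gamma(U,L^{-n!}) \]
generate an invertible $\Ol^+_D$-submodule of $L^{-n!}$ which does not depend on $U$, and they agree modulo $p$ on the overlaps.

\emph{Step 2: the model.} Let $\mathcal Y$ be a flat projective model of $Y$ to which $L$ extends as an ample line bundle. The map $D\ra Y$ is \'etale, separated and quasi-compact. By the flattening theorem (\cite{BL} II, sec.~5), it has a separated quasi-finite formal model $\Df_0\ra \mathcal Y'$, where $\mathcal Y'$ is an admissible blow-up of the completion of $\mathcal Y$. An admissible blow-up has a relatively ample line bundle which is trivial on the generic fibre, and a separated quasi-finite morphism is quasi-affine. Hence every admissible blow-up $\Df$ of $\Df_0$ satisfies (1) and (2).

Step 1 involves only finitely many quasi-compact open subsets and finitely many sections of $\Ol^+$ on them. By Raynaud's theory (\cite{BL} I), we can choose $\Df$ so that they all come from $\Df$. The $e_{l,U,i}$ then generate a line bundle $\Nc$ extending $L^{-n!}$, and they glue on $\Df_k$. This gives (3). Likewise the $a_{f_j,U,i}$ glue to a morphism
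\[ h:\Df_k\lra \A_k^{Nn}. \]

\emph{Step 3: $h$ is proper.} The morphism $h$ is separated and of finite type. It suffices to check the valuative criterion at the generic points. So let $\zeta$ be a generic point of $\Df_k$, and let $R$ be a valuation ring of $k(\zeta)$ containing $k$ and the coordinates of $h$. We must show that $R$ has a centre on $\Df_k$.

Choose a point $y\in \wt D(C',\Ol_{C'})$ which specializes to $\zeta$, with $C'$ algebraically closed. Extend $R$ to a valuation ring $R'$ of the residue field of $C'$, and let $C'^+\subset \Ol_{C'}$ be the preimage of $R'$. As $Y$ is proper and $\wt Y\ra Y$ is a $G(F)$-torsor, $y$ extends to a point of $\wt Y(C',C'^+)$. By (\ref{eq:charpoly}), the residues of the $f_j(\gamma y)$ are integral over $R$. Hence $f_j(\gamma y)\in C'^+$ for all $j$ and all $\gamma\in K$. The extended point therefore lies in $\wt D$, and the specialization of its closed point is a centre of $R$.
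\end{proof}

\begin{proposition}\label{prop:vanishing}
We have $H^i(D_{K,\varpi},L^a)=0$ for all $i>0$ and all $a\in \Z$.
\end{proposition}

\begin{proof}
Take $\Df$ as in lemma \ref{lemma:model}. A suitable product $\mathcal B$ of positive powers of $\Ac$ and $\Nc$ is ample on $\Df_k$ and has \emph{trivial} generic fibre. Put $\Lc'=\Lc^a\otimes \mathcal B^\nu$. Its generic fibre is $L^a$. Since $\Df_k$ is proper over a noetherian affine scheme, Serre's theorem gives $H^i(\Df_k,\Lc')=0$ for all $i>0$ when $\nu$ is large.

Let $\check C^\bullet$ be the alternating \v Cech complex of $\Lc'$ for a finite affine covering of $\Df$. Its terms are $p$-adically complete and torsion free. The ring $\Ol_C/p$ has a coefficient field, and is the filtered union of its artinian local $k$-subalgebras. So the scheme $\Df\otimes\Ol_C/p$, with its covering and its line bundle, descends to a flat scheme over such a subalgebra $A$. Over $A$ the higher cohomology vanishes, by d\'evissage to the special fibre. A bounded complex of flat modules which is exact in positive degrees stays so after base change. Hence $\check C^\bullet/p$ is exact in positive degrees. By successive approximation so is $\check C^\bullet$. Finally, $\check C^\bullet[1/p]$ computes $H^*(D,L^a)$.
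\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Write $G_{ad}=\prod_i G_i$ as a product of $F$-simple groups, and let $r_i$ be the $F$-rank of $G_i$. Accordingly $\Fc=\prod_i\Fc_i$ and $\Fc^a=\prod_i \Fc_i^a$.

\begin{theorem}\label{theo:main}
For a closed subvariety $Y\subset \Fc$, the following are equivalent:
\begin{enumerate}
\item some translate $gY$, with $g\in G(C)$, is contained in $\Fc^a$;
\item a general translate of $Y$ is contained in $\Fc^a$;
\item for each $i$, the image of $Y$ in $\Fc_i$ has dimension at most $r_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
All three conditions can be checked on the projections of $Y$. We may thus assume that $G$ is adjoint and $F$-simple, of rank $r$. Put $m=\dim Y$. Clearly (2) implies (1).

\medskip\noindent
{\bf (3)$\Rightarrow$(2).} Let $S=\Fc^{\an}\setminus \Fc^a$. By corollary \ref{coro:bezout Newton} and proposition \ref{prop:codim}, every component of $\ov S$ has codimension at least $r+1>m$. So $[Y]\cdot\cl(S)=0$, and theorem \ref{theo:bezout} applies.

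\medskip\noindent
{\bf (1)$\Rightarrow$(3).} We may assume that $Y\subset \Fc^a$, and we use the notation of section \ref{sec:vanishing}. The barycentric subdivision of the Bruhat-Tits building of $G(F)$ is a contractible simplicial complex of dimension $r$. It has finitely many orbits of simplices. The stabilizer $K_\tau$ of a simplex $\tau$ is compact open and fixes $\tau$ pointwise. The chain complex is thus a resolution of $\Z$ by smooth $G(F)$-modules, whose term of degree $j$ is $\bigoplus_\tau \Z[G(F)/K_\tau]$. Here $\tau$ runs through representatives of the $j$-simplices.

Twisting by the torsor $\wt Y$, we get an exact sequence of sheaves on $Y_{\et}$
\[ 0\ra P_r\ra \cdots\ra P_0\ra \Z\ra 0,\qquad P_j=\bigoplus_{\tau}f_{\tau!}\Z , \]
where $f_\tau:Y_{K_\tau}\ra Y$ is the projection. The differentials are signed sums of maps induced by morphisms $Y_{K_\tau}\ra Y_{K_{\tau'}}$. These send quasi-compact subsets to quasi-compact subsets. We can therefore choose arbitrarily large open subsets $D_\tau=D_{K_\tau,\varpi_\tau}$, by descending induction on $\dim\tau$, such that the sheaves
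\[ P'_j=\bigoplus_\tau (f_\tau|_{D_\tau})_!\Z \]
form a subcomplex. The complex $P_\bullet$ is the filtered union of these subcomplexes $P'_\bullet$.

The space $Y$ is quasi-compact and quasi-separated, so its \'etale cohomology commutes with filtered colimits. The class $1\in H^0(Y_{\et},\Z)=H^0(Y_{\et},P_\bullet)$ thus comes from some $P'_\bullet$. In other words, the augmentation $P'_\bullet\ra \Z$ has a section in the derived category. For every $a\in\Z$ we obtain an injection
\[ H^m(Y,L^a)=\Ext^m_{Y_{\et}}(\Z,L^a)\hookrightarrow \Ext^m_{Y_{\et}}(P'_\bullet,L^a). \]
The target is computed by a spectral sequence with
\[ E_1^{j,i}=\Ext^i_{Y_{\et}}(P'_j,L^a)=\bigoplus_{\dim\tau=j}H^i(D_\tau,L^a). \]
By proposition \ref{prop:vanishing}, this term is zero unless $i=0$ and $0\leq j\leq r$. Hence $H^m(Y,L^a)=0$ if $m>r$. But by GAGA and Serre duality, $H^m(Y,L^a)$ is dual to $H^0(Y,\omega_Y\otimes L^{-a})$, where $\omega_Y$ is the dualizing sheaf. This is non-zero for $a\ll 0$. Therefore $m\leq r$.
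\end{proof}

\begin{corollary}\label{coro:max}
Suppose that $G_{ad}$ is $F$-simple of rank $r$, and that $\mu$ is not central.
\begin{enumerate}
\item The largest dimension of a projective subvariety of $\Fc^a$ is $r$. It is attained by smooth linear sections of $\Fc$.
\item We have $\Fc^a=\Fc^{\an}$ if and only if $d=r$.
\item If $d>r$, the non-admissible locus has codimension exactly $r+1$. Every Schubert class of codimension $r+1$ occurs in its class with a positive coefficient.
\end{enumerate}
\end{corollary}

\begin{proof}
The dimension of a non-trivial flag variety of a simple group is at least the absolute rank of the group. So $d\geq r$, and (1) and (2) follow from the theorem and Bertini's theorem. For (3), let $S$ be the non-admissible locus. Every translate of a Schubert variety $Y$ of dimension $r+1$ meets $S$, so $[Y]\cdot \cl(S)\neq 0$ by theorem \ref{theo:bezout}. All components of $\ov S$ have codimension at least $r+1$. So this product is the coefficient in $\cl(S)$ of the Schubert class dual to $[Y]$.
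\end{proof}

\section{Examples and questions}\label{sec:examples}

The equality $d=r$ in corollary \ref{coro:max} holds only if $G_{ad}$ is a restriction of scalars of $\mathrm{PGL}_{r+1}$ and $\Fc=\PP^r$. We recover in this way Rapoport's classification \cite{Ra} in the basic case. For all other data, the smooth projective varieties of corollary \ref{coro:max}~(1) are the largest complete bases on which the local system lives, and can be seen as substitutes for the Gross-Hopkins period space.

When $B(G,\mu)$ is fully Hodge-Newton decomposable, the non-admissible locus is a union of Schubert varieties by \cite{CFS}. The next two examples lie at the opposite extreme: $J_b$ is anisotropic modulo its centre, so every point is weakly admissible and no non-admissible point is classical.

\begin{example}
Let $G=\GL_5$ and $\mu=(1,1,0,0,0)$. This is the case in which Hartl found non-admissible points \cite{Har}. Here $\Fc=\Gr(2,5)$, $d=6$ and $r=4$. Every hypersurface of $\Fc$ contains a non-admissible point. Every subvariety of codimension at least $2$ can be moved off the non-admissible locus.
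\end{example}

\begin{example}
For a single stratum, dimension alone does not decide whether it is met. Let $G=\GL_7$ and $\mu=(1,1,1,0,0,0,0)$, so that $\E_b=\Ol(-3/7)$. A subspace $V$ of the fibre of $\E_b(\infty)$ at $\infty$ defines a bundle $\E_b\subset \E_{b,V}\subset \E_b(\infty)$, and $\Fc$ parametrizes the subspaces of dimension $3$. By \cite{CFS} prop.~5.2, there is a subspace $V$ of dimension $6$ with $\E_{b,V}\simeq \Ol(3/7)$. For $x\subset V$ we have $\E_{b,x}\subset \E_{b,V}$, so all slopes of $\E_{b,x}$ are at most $3/7$. Thus $Y=\Gr(3,V)$, which has dimension $9$, does not meet $\Fc^{\geq[b']}$ for $\E_{b'}=\Ol(1/2)\oplus \Ol(-1/5)$. This stratum is non-empty, of codimension $7$.
\end{example}

By theorem \ref{theo:bezout}, the Newton strata that a subvariety is forced to meet are governed by finitely many combinatorial data, namely the Schubert classes occurring in the $\cl(\Fc^{\geq [b']})$. Corollary \ref{coro:max} determines what is needed for the union of all non-basic strata. We have not determined these data for the individual strata.

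\begin{question}
Which Schubert classes have non-zero product with $\cl(\Fc^{\geq[b']})$?
\end{question}

We used that $b$ is basic in (M1), hence in the proof that the strata are pro-analytic, and again in lemma \ref{lemma:functions}.

\begin{question}
Does theorem \ref{theo:bezout} hold for the Newton strata attached to a non-basic $b$? What is then the largest dimension of a projective subvariety of the admissible locus?
\end{question}

\begin{thebibliography}{99}

\bibitem{Be} V. Berkovich, \textsl{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys and Monographs 33, Amer. Math. Soc., 1990.

\bibitem{BL} S. Bosch, W. L\"utkebohmert, \textsl{Formal and rigid geometry I, II}, Math. Ann. 295 (1993), 291--317, and 296 (1993), 403--429.

\bibitem{CS} A. Caraiani, P. Scholze, \textsl{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017), 649--766.

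\bibitem{Ch} M. Chen, \textsl{Fargues-Rapoport conjecture for $p$-adic period domains in the non-basic case}, J. Eur. Math. Soc. 25 (2023).

\bibitem{CFS} M. Chen, L. Fargues, X. Shen, \textsl{On the structure of some $p$-adic period domains}, Cambridge J. Math. 9 (2021); arXiv:1710.06935. Numbers refer to the arXiv version.

\bibitem{CoFo} P. Colmez, J.-M. Fontaine, \textsl{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000), 1--43.

\bibitem{Du} A. Ducros, \textsl{Families of Berkovich spaces}, Ast\'erisque 400 (2018).

\bibitem{FS} L. Fargues, P. Scholze, \textsl{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{FM} R. Friedman, J. Morgan, \textsl{Holomorphic principal bundles over elliptic curves II: the parabolic construction}, J. Differential Geom. 56 (2000), 301--379.

\bibitem{GL} I. Gleason, J. Louren\c co, \textsl{On the connectedness of $p$-adic period domains}, arXiv:2210.08625.

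\bibitem{GS} P. Griffiths, W. Schmid, \textsl{Locally homogeneous complex manifolds}, Acta Math. 123 (1969), 253--302.

\bibitem{Han} D. Hansen, \textsl{On the supercuspidal cohomology of basic local Shimura varieties}, preprint.

\bibitem{Har} U. Hartl, \textsl{On a conjecture of Rapoport and Zink}, Invent. Math. 193 (2013), 627--696.

\bibitem{He1} X. He, \textsl{Geometric and homological properties of affine Deligne-Lusztig varieties}, Ann. of Math. 179 (2014), 367--404.

\bibitem{He2} X. He, \textsl{Kottwitz-Rapoport conjecture on unions of affine Deligne-Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 1125--1141.

\bibitem{HS} S. Helmke, P. Slodowy, \textsl{On unstable principal bundles over elliptic curves}, Publ. Res. Inst. Math. Sci. 37 (2001), 349--395.

\bibitem{Kl} S. Kleiman, \textsl{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.

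\bibitem{Mi} Y. Mieda, \textsl{On Siegel domains in $p$-adic period spaces}, arXiv:2611.40359.

\bibitem{Ra} M. Rapoport, \textsl{Accessible and weakly accessible period domains}, appendix to P. Scholze, \textsl{On the $p$-adic cohomology of the Lubin-Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 811--863.

\bibitem{RZ} M. Rapoport, T. Zink, \textsl{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton Univ. Press, 1996.

\bibitem{Sc} P. Scholze, \textsl{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013), e1.

\bibitem{SW1} P. Scholze, J. Weinstein, \textsl{Moduli of $p$-divisible groups}, Cambridge J. Math. 1 (2013), 145--237.

\bibitem{SW2} P. Scholze, J. Weinstein, \textsl{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, Princeton Univ. Press, 2020.

\bibitem{Sh} X. Shen, \textsl{Harder-Narasimhan strata and $p$-adic period domains}, Trans. Amer. Math. Soc. 376 (2023).

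\bibitem{Shr} V. Shram, \textsl{Cocompactness in $p$-adic period domains}, arXiv:2611.40733.

\bibitem{Ti} J. Tits, \textsl{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, part 1, Amer. Math. Soc., 1979, 29--69.

\bibitem{Vi} E. Viehmann, \textsl{On Newton strata in the $B_{dR}^+$-Grassmannian}, Duke Math. J. 173 (2024).

\bibitem{Ya} J. Yang, \textsl{Steinness of the basic $\GL_n$ local Shimura tower in odd rank}, arXiv:2609.22921.

\end{thebibliography}

\end{document}
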